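\documentclass[11pt,a4paper,reqno]{amsart}
\usepackage{amssymb,amsmath,amsthm,mathrsfs}
\usepackage[colorlinks]{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}

\newcommand\cA{\mathscr{A}}
\newcommand\cH{\mathscr{H}}
\newcommand\cL{\mathscr{L}}
\newcommand\cM{\mathscr{M}}
\newcommand\cS{\mathscr{S}}
\newcommand\BR{\mathbb{R}}
\newcommand\BZ{\mathbb{Z}}
\newcommand\One{\mathbf{1}}
\newcommand\wrt{\,\mathrm{d}}
\newcommand\vep{\varepsilon}
\newcommand\vp{\varphi}

\begin{document}

\title[Spherical maximal operators]{Spherical maximal operators\\ on manifolds of pinched negative curvature}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study maximal averages over geodesic spheres of arbitrary radius on complete $n$-dimensional manifolds, $n\geq 2$, with sectional curvature between $-b^2$ and $-a^2<0$ and bounded derivatives of the curvature. We prove that the maximal operator associated to the spherical means is bounded on $L^p$ if and only if $p>n/(n-1)$, and we deduce a pointwise ergodic theorem in finite volume. On simply connected manifolds we also consider averages with respect to area. Their maximal operator is bounded for $p>\max\big(b/a,n/(n-1)\big)$ if $b<2a$, and this threshold cannot be lowered. If $b>2a$, it may be unbounded for every finite $p$.
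\end{abstract}

\maketitle

\section{Introduction}

This paper establishes sharp $L^p$ bounds for maximal averages over geodesic spheres, of unrestricted radius, on manifolds of \textit{variable} negative curvature.

Let $M$ be a complete connected Riemannian manifold of dimension $n\geq2$, with Riemannian measure $\mu$. Denote by $\Sigma_x$ the unit sphere in $T_xM$, by $\mathrm{d}v$ its normalised measure, and by $\gamma_v$ the geodesic with initial velocity $v$. The \textit{spherical means} of $f$ (see \cite{Su}) and the associated maximal function are
$$
L_tf(x):=\int_{\Sigma_x}f\big(\gamma_v(t)\big)\wrt v
\qquad\hbox{and}\qquad
\cL f(x):=\sup_{t>0}\,L_t|f|(x).
$$
If $M$ is simply connected and negatively curved, then one may also average over the sphere $S_t(x)$ with respect to its area $A$, and set
$$
\cS f(x):=\sup_{t>0}\,\frac{1}{A(S_t(x))}\int_{S_t(x)}|f|\wrt A.
$$
This operator dominates the centred Hardy--Littlewood maximal operator $\cM$. On hyperbolic space $\cL=\cS$, but in general the density of one average with respect to the other can be exponentially large in $t$. We write $p_n:=n/(n-1)$.

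On $\BR^n$ the operator $\cL$ is bounded on $L^p$ exactly when $p>p_n$, by the theorems of E.M.~Stein \cite{St} for $n\geq3$ and J.~Bourgain \cite{Bo} for $n=2$. The same holds on hyperbolic space, by work of A.~El~Kohen \cite{EK} and A.~Ionescu \cite{I}; see \cite{DP,W} for recent developments on rank one symmetric spaces. A.~Nevo \cite{N} and Nevo and Stein \cite{NS} proved maximal and pointwise ergodic theorems for spheres in actions of $SO^0(n,1)$, $n\geq3$, which apply to hyperbolic manifolds of finite volume. All these results rest on Fourier analysis on a transitive group of isometries.

For general metrics, C.D.~Sogge and Stein \cite{SS} and Sogge \cite{So1} obtained the range $p>p_n$ when the radius is confined to a bounded interval below the injectivity radius. This restriction is also present in the more recent works \cite{BHS,GLRS}. Large radii have been investigated for balls. M.~Levi, S.~Meda, F.~Santagati and M.~Vallarino \cite{LMSV} determined the sharp range of $p$ for $\cM$ on trees with pinched valence. N.~Chalmoukis, Meda and Santagati \cite{CMS} then showed that $\cM$ is bounded for $p>b/a$ on Cartan--Hadamard manifolds with curvature between $-b^2$ and $-a^2$, provided that $b<2a$; see also \cite{Str,MPSV}.

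This leaves open the question whether the theorem of Stein and Bourgain holds in variable negative curvature, even on a compact surface or on its universal cover. To the best of our knowledge, no bound for $\cL$ or $\cS$ with $p<\infty$ was available in this generality. For $0<a\leq b$, we denote by $\Xi_{a,b}$ the class of all $M$ whose sectional curvatures lie in $[-b^2,-a^2]$ and whose curvature tensor has bounded covariant derivatives of each order. Every compact manifold of negative curvature, and each of its covers, belongs to one of these classes. We set $\tau:=b/a$.

We prove that, for every $M$ in $\Xi_{a,b}$, the operator $\cL$ is bounded on $L^p(M)$ if and only if $p>p_n$ (see Theorem~\ref{t: main}~(i)). There is no restriction on $\tau$, and no assumption on the injectivity radius, the volume or the spectrum of $M$. If $M$ has finite volume, then $L_tf$ converges almost everywhere to the mean of $f$ as $t$ tends to infinity, for all $f$ in $L^p(M)$, $p>p_n$ (see Theorem~\ref{t: main}~(ii)).

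By contrast, the behaviour of $\cS$ depends on the pinching. We show that if $\tau<2$, then $\cS$ is bounded on $L^p$ for $p>\max(\tau,p_n)$ (see Theorem~\ref{t: area}). Neither $\tau$ nor $p_n$ can be replaced by a smaller number, and if $\tau>2$, then $\cS$ may be bounded only for $p=\infty$ (see Proposition~\ref{p: examples}). We do not decide the borderline cases $p=\tau>p_n$ and $\tau=2$.

Our starting point is the idea of \cite{LMSV}: on a space without symmetries, dominate the averages by a positive model kernel that obeys a Kunze--Stein estimate. There the model lives on a homogeneous tree. Here it is $\Theta^{-1/2}$, where $\Theta$ is the volume density in polar coordinates. We prove its Kunze--Stein estimate by splitting spheres as in \cite[Lemma~2.1]{LMSV} and applying a Schur test in the manner of C.~Herz \cite{He}. Now $\Theta^{-1/2}$ is also the leading amplitude of the resolvent of the Laplacian. Hence the same estimate controls the error in a global parametrix, and it yields the full Euclidean gain of regularity on spheres of radius $r$, with a loss which is only polynomial in $r$. At frequency $\lambda$ this takes care of the radii up to $C\log\lambda$. Larger radii are reduced to these by means of a maximal inequality for shells of unit width.

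Other ingredients have well known antecedents. Parametrices on the universal cover go back to P.~B\'erard \cite{Be}, and long time expansions of this kind in negative curvature appear in \cite{AN}. The integration of the resolvent along a horizontal line is as in T.~Kato's theory of smooth operators \cite{Ka}. Our treatment of shells is inspired by the arguments of A.~Bufetov \cite{Bu} for free groups and of L.~Bowen and Nevo \cite{BN} for Lie groups of rank one.

Section~\ref{s: prel} collects geometric facts. The Kunze--Stein estimate and its consequences are in Section~\ref{s: KS}, and shells are treated in Section~\ref{s: shells}. We study $\cL$ in Section~\ref{s: L}, postponing to Section~\ref{s: surfaces} the additional work required by surfaces. Section~\ref{s: S} deals with $\cS$.

The letters $c$ and $C$ stand for positive constants that may change at each occurrence. They may depend on $n$, $a$, $b$, the curvature bounds, $p$ and the order of differentiation, but never on points, radii, frequencies or functions. We write $U\asymp V$ if $cV\leq U\leq CV$.

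\section{Preliminaries}\label{s: prel}

Throughout, $M$ is in $\Xi_{a,b}$ and $X$ is its universal cover, with distance $d$, open balls $B_r(x)$, geodesic segments $[x,y]$ and deck group $\Gamma$. Functions on $M$ are identified with $\Gamma$-invariant functions on $X$. The geodesic flow $g_t$ preserves the measure $\mathrm{d}v\wrt\mu$ on the unit tangent bundle $T^1M$. If $F$ is a $\Gamma$-invariant function on $X\times X$, nonnegative or integrable modulo $\Gamma$, then unfolding gives
\begin{equation}\label{f: transport}
\int_M\int_XF(x,y)\wrt\mu(y)\wrt\mu(x)=\int_M\int_XF(x,y)\wrt\mu(x)\wrt\mu(y).
\end{equation}
It suffices to prove maximal inequalities for $f$ in $C_c(M)$: they extend to lower semicontinuous functions by monotone convergence, and then to Borel functions by outer regularity.

The space $X$ is $\mathrm{CAT}(-a^2)$, hence Gromov hyperbolic, and the distance between two geodesics is a convex function of time (see \cite{BH}). In normal coordinates on balls of a fixed radius, the metric and its inverse have bounded derivatives of each order, uniformly in the centre. In particular $\mu(B_1(x))\asymp1$. We shall use the Landau--Kolmogorov inequality in the following form: if all derivatives of $u$ are bounded on $B_1(x)$, and $|u|\leq C\theta$ there, with $\theta\leq1$, then
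\begin{equation}\label{f: LK}
|\nabla^ku|\leq C\,\theta^{1/2}\quad\hbox{on $B_1(x)$},\qquad k=1,2,\ldots.
\end{equation}

Set $\rho_x:=d(x,\cdot)$, and define $\Theta$ by $\mathrm{d}\mu(y)=\Theta(x,y)\wrt t\wrt v$, where $y=\gamma_v(t)$ and $v\in\Sigma_x$. The derivative of $\log\Theta(x,\cdot)$ along $\nabla\rho_x$ is $\Delta\rho_x$. By the comparison theorems, the eigenvalues of $\nabla^2\rho_x$ on $(\nabla\rho_x)^\perp$ lie between $a$ and $b\coth(b\rho_x)$, and
\begin{equation}\label{f: comparison}
c\,e^{(n-1)a\,d(x,y)}\leq\Theta(x,y)\leq C\,e^{(n-1)b\,d(x,y)}\qquad\hbox{if $d(x,y)\geq1$}.
\end{equation}
Consider the two Jacobi tensors along $[x,y]$ that vanish at $x$ and at $y$. Their Wronskian is constant. Evaluating its determinant at the endpoints and at an interior point $m$, we find that $\Theta$ is symmetric and that
\begin{equation}\label{f: Wronskian}
c_n\,\Theta(x,y)=\Theta(x,m)\,\Theta(m,y)\,\det\big(\nabla^2\rho_x+\nabla^2\rho_y\big)(m).
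\end{equation}
Here $c_n$ is the area of the unit sphere in $\BR^n$, and the determinant is taken on the orthogonal complement of $[x,y]$.

\begin{lemma}\label{l: derivatives}
Fix $x$ in $X$ and write $\rho$ for $\rho_x$. The following hold on $\{\rho\geq1\}$, uniformly in $x$:
\begin{enumerate}
\item[(i)] all derivatives of positive order of $\rho$ and of $\log\Theta(x,\cdot)$ are bounded;
\item[(ii)] suppose that $l\geq0$, that all derivatives of $u$ are bounded at the points of $\{\rho=1\}$, and that $h:=\partial_\rho u$ satisfies $|\nabla^kh|\leq C\rho^l$ for each $k\geq0$. Then $|\nabla^ku|\leq C\rho^l$ for each $k\geq1$.
\end{enumerate}
\end{lemma}

\begin{proof}
Set $N:=\nabla\rho$. Differentiate $h=\langle N,\nabla u\rangle$ $k$ times and reorder the derivatives by the Ricci identity. We obtain
\begin{equation}\label{f: damped}
(\nabla_N\nabla^ku)(e_1,\ldots,e_k)+\sum_{i=1}^k\nabla^ku(e_1,\ldots,\nabla_{e_i}N,\ldots,e_k)=\nabla^kh(e_1,\ldots,e_k)+E.
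\end{equation}
The term $E$ is a sum of contractions of $\nabla^ju$, $1\leq j\leq k-1$, either with $\nabla^{k+2-j}\rho$, or with a bounded tensor made of $N$, $\nabla N$ and derivatives of the curvature. Denote by $T$ the restriction of $\nabla^ku$ to $N^\perp$. The bundle $N^\perp$ is parallel along radial geodesics, and $\nabla N\geq a$ on it. Therefore
$$
\partial_\rho|T|\leq-ka\,|T|+|\nabla^kh|+|E|.
$$
The components of $\nabla^ku$ with an entry equal to $N$ are expressed, by the identity of order $k-1$ and the Ricci identity, in terms of $\nabla^{k-1}h$ and of derivatives of $u$ of lower order. Thus (ii) follows by induction on $k$, once the derivatives of $\rho$ are known to be bounded.

To bound these, take $u=\rho$, $h=1$ and $k\geq3$. The two exceptional parts of $E$, those with $j=1$ and $j=2$ in the first group, are a second copy of the left hand side of \eqref{f: damped}, up to curvature terms. Moving them to the left, we get an identity of the same form, whose right hand side involves only derivatives of $\rho$ of order at most $k-1$. The same induction applies, starting from the bound for $\nabla^2\rho$.

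Finally, apply (ii) with $u=\log\Theta(x,\cdot)$, $h=\Delta\rho$ and $l=0$.
\end{proof}

It is convenient to set $J:=1+\Theta$. Then $J\asymp\Theta$ at distances at least $1$, the function $\log J$ is Lipschitz in each variable, and
\begin{equation}\label{f: mass}
\int_{|d(x,y)-r|\leq R}\frac{\mathrm{d}\mu(y)}{J(x,y)}\leq2R.
\end{equation}
For $u$ in $\Sigma_z$ and $t\geq0$, define the \textit{shadow}
$$
O_t(u,R):=\big\{w\in\Sigma_z:d(\gamma_w(t),\gamma_u(t))<R\big\},
$$
and denote its measure by $|O_t(u,R)|$.

\begin{lemma}\label{l: geometry}
The following hold, with constants in {\rm (i)} and {\rm (ii)} depending on $R$:
\begin{enumerate}
\item[(i)] if $d(m,[x,y])\leq R$, then $J(x,y)\asymp J(x,m)\,J(m,y)$;
\item[(ii)] if $R\geq2$, then $|O_t(u,R)|\asymp J(z,\gamma_u(t))^{-1}$;
\item[(iii)] suppose that $d(q,x)\geq s\geq4$, and that $x'$ is within distance $2$ of the point of $[q,x]$ at distance $s$ from $q$. Then, on $B_1(q)$,
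$$
|\nabla(\rho_x-\rho_{x'})|\leq Ce^{-as}\qquad\hbox{and}\qquad|\nabla^k(\rho_x-\rho_{x'})|\leq Ce^{-as/2},\quad k\geq2.
$$
\end{enumerate}
\end{lemma}

\begin{proof}
Since $\log J$ is Lipschitz, in (i) we may assume that $m$ lies on $[x,y]$ at distance at least $1$ from both endpoints. Then the determinant in \eqref{f: Wronskian} is comparable to $1$.

Part (ii) is clear for $t\leq2$. For $t>2$, the set $\{\gamma_w(t'):w\in O_t(u,R),\ |t'-t|<1\}$ contains $B_1(\gamma_u(t))$ and is contained in $B_{R+1}(\gamma_u(t))$. It suffices to compute its volume in polar coordinates at $z$.

As for (iii), if $y$ is in $B_1(q)$, then $[y,x]$ passes within distance $3$ of $x'$, by convexity. Comparison with curvature $-a^2$ shows that the angle at $y$ between $x$ and $x'$ is at most $Ce^{-as}$. This is the first estimate, and the second follows from \eqref{f: LK}.
\end{proof}

We shall use the spherical maximal theorem for bounded radii (see \cite{SS} and \cite{So2} for $n\geq3$, and \cite{So1,BHS} for $n=2$). It states that, for $p>p_n$,
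$$
\Big\|\sup_{0<t\leq7}L_t|f|\Big\|_{L^p(B_1(q))}\leq C\,\|f\|_{L^p(B_8(q))}\qquad\forall q\in X.
$$
Here, and in the other local results on oscillatory integrals that we quote, the constants depend only on finitely many derivatives of the data and on lower bounds for the determinants in the hypotheses. Thus $C$ is independent of $q$. Raising to the power $p$, integrating over $q$ in $M$ and using \eqref{f: transport}, we get
\begin{equation}\label{f: local}
\Big\|\sup_{0<t\leq7}L_t|f|\Big\|_{L^p(M)}\leq C\,\|f\|_{L^p(M)}.
\end{equation}

\section{A Kunze--Stein estimate and its consequences}\label{s: KS}

All the results of this section concern $X$.

\begin{lemma}\label{l: KS}
For $r\geq0$, the operator with kernel $J(x,y)^{-1/2}\,\One_{\{|d(x,y)-r|\leq1\}}$ has norm at most $C(1+r)$ on $L^2(X)$.
\end{lemma}

\begin{proof}
Fix $o$ in $X$ and set $h:=J(o,\cdot)^{-1/2}$. Given $x$, denote by $x_k$ the point of $[x,o]$ at distance $k$ from $x$. Suppose that $|d(x,y)-r|\leq1$. By hyperbolicity, there is an integer $k\leq r+C$ such that $x_k$ is within distance $C$ of both $[x,y]$ and $[o,y]$. Then $|d(x_k,y)-(r-k)|\leq C$. Lemma~\ref{l: geometry}~(i), applied to the three sides of the triangle, gives
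$$
J(x,y)^{-1/2}\,h(y)\asymp\big[J(x,x_k)\,J(o,x_k)\big]^{-1/2}J(x_k,y)^{-1}\asymp h(x)\,J(x_k,y)^{-1}.
$$
By \eqref{f: mass}, the integral over the points $y$ that correspond to a given $k$ is at most $Ch(x)$. We sum over $k$ and apply Schur's test to our symmetric kernel.
\end{proof}

Next we construct a parametrix. Fix $x$, write $\rho=\rho_x$ and $\Theta=\Theta(x,\cdot)$, and set $Pu:=\Theta^{1/2}\Delta(\Theta^{-1/2}u)$. Since $\Delta\rho=\partial_\rho\log\Theta$,
\begin{equation}\label{f: conjugation}
(\Delta+z^2)\big(e^{iz\rho}\,\Theta^{-1/2}u\big)=e^{iz\rho}\,\Theta^{-1/2}\big(2iz\,\partial_\rho u+Pu\big).
\end{equation}
Define $\beta_k=\beta_k(x,\cdot)$ on $\{\rho\geq1\}$ by the conditions
$$
\beta_0=1,\qquad2i\,\partial_\rho\beta_{k+1}=-P\beta_k,\qquad\beta_{k+1}=0\ \hbox{on $\{\rho=1\}$}.
$$
By Lemma~\ref{l: derivatives} and induction,
\begin{equation}\label{f: beta}
|\nabla^l\beta_k|\leq C\rho^k\qquad\forall l\geq0.
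\end{equation}
Choose a smooth function $\eta$ that vanishes near $(-\infty,1]$ and equals $1$ on $[2,\infty)$. For $z=\sigma+i\vep$, with $\sigma$ real and $0<\vep\leq1$, set $\beta:=\sum_{k=0}^nz^{-k}\beta_k$ and
$$
K_zf(x):=\int_X\eta(\rho)\,e^{iz\rho}\,\Theta^{-1/2}\,\beta\,f\wrt\mu.
$$

\begin{proposition}\label{p: parametrix}
For every $f$ in $L^2(X)$ and every $\vep$ in $(0,1]$,
$$
\int_{\BR}(1+|\sigma|)^{n-1}\,\|K_{\sigma+i\vep}f\|_2^2\wrt\sigma\leq C\vep^{-C}\,\|f\|_2^2.
$$
\end{proposition}

\begin{proof}
By Lemma~\ref{l: KS}, a kernel dominated by $\rho^ne^{-\vep\rho}J^{-1/2}$ defines an operator of norm at most $C\vep^{-n-2}$ on $L^2(X)$. Since $|z|\geq\vep$, it follows from \eqref{f: beta} that $\|K_z\|\leq C\vep^{-C}$. This disposes of the range $|\sigma|\leq1$.

Suppose that $|\sigma|>1$. By \eqref{f: conjugation} and the definition of $\beta_k$,
\begin{equation}\label{f: parametrix}
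K_z(\Delta+z^2)g=z\,D_zg+z^{-n}E_zg\qquad\forall g\in C_c^\infty(X),
\end{equation}
where $D_z$ and $E_z$ have kernels
$$
e^{iz\rho}\,\Theta^{-1/2}\big(2i\eta'\beta+z^{-1}[P,\eta]\beta\big)\qquad\hbox{and}\qquad\eta\,e^{iz\rho}\,\Theta^{-1/2}P\beta_n.
$$
As above, $\|E_z\|\leq C\vep^{-n-2}$. The kernel of $D_z$ is the product of $e^{i\sigma d(x,y)}$ and an amplitude supported where $1\leq d(x,y)\leq2$, with uniformly bounded derivatives in both variables. On this set the mixed Hessian of $d$ has $n-1$ singular values comparable to $1$. We use a uniformly locally finite partition of unity, freeze one coordinate of $x$ and one of $y$, and apply H\"ormander's $L^2$ estimate for nondegenerate oscillatory integral operators \cite{Ho}. This gives $\|D_z\|\leq C|\sigma|^{-(n-1)/2}$.

The Laplacian is essentially self-adjoint on $C_c^\infty(X)$, so \eqref{f: parametrix} extends to $g=(\Delta+z^2)^{-1}f$. Hence
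$$
\|K_zf\|_2\leq C\vep^{-n-2}\,|\sigma|^{-(n-1)/2}\,\big\|z(\Delta+z^2)^{-1}f\big\|_2.
$$
For real $\xi$ we have $2z/(z^2-\xi^2)=(z-\xi)^{-1}+(z+\xi)^{-1}$, whence $\int_\BR|z/(z^2-\xi^2)|^2\wrt\sigma\leq\pi/\vep$. The spectral theorem now gives the required estimate.
\end{proof}

We shall use a localised form of this result, which allows arbitrary smooth amplitudes. Set $I_0:=[-2,2]$ and $I_j:=\{2^{j-1}\leq|\sigma|\leq2^{j+1}\}$ for $j\geq1$. Given a continuous function $f$, define
$$
G(x,q,\sigma):=\sup_\alpha\Big|\int_Xe^{i\sigma d(x,y)}\alpha(y)f(y)\wrt\mu(y)\Big|,\qquad F_j(x,q):=\int_{I_j}G(x,q,\sigma)\wrt\sigma.
$$
The supremum is over all $\alpha$ in $C_c^\infty(B_{1/2}(q))$ with $\|\alpha\|_{C^{n+1}}\leq1$. Clearly $G(x,q,\sigma)\leq f^\flat(q):=\int_{B_1(q)}|f|\wrt\mu$.

\begin{proposition}\label{p: local}
Suppose that $r\geq5$, $j\geq0$ and $q\in X$. The following hold:
\begin{enumerate}
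\item[(i)] $\displaystyle\int_{|d(x,q)-r|\leq1}\int_{I_j}G(x,q,\sigma)^2\wrt\sigma\,\frac{\mathrm{d}\mu(x)}{J(x,q)}\leq Cr^C\,2^{j(1-n)}\int_{B_1(q)}|f|^2\wrt\mu$;
\item[(ii)] if $1\leq p\leq2$ and $p'$ is the conjugate exponent, then
$$
\int_{|d(x,q)-r|\leq1}F_j(x,q)^p\,\frac{\mathrm{d}\mu(x)}{J(x,q)}\leq Cr^C\,2^{jp(1-n/p')}\int_{B_1(q)}|f|^p\wrt\mu.
$$
\end{enumerate}
\end{proposition}

\begin{proof}
First we prove (i). Let $C_0$ be a large constant. If $2^j\leq C_0r$, then the estimate follows from the bound $G\leq f^\flat$ and \eqref{f: mass}. Otherwise, take $\sigma$ in $I_j$ and $z=\sigma+i/r$. By \eqref{f: beta}, on $B_1(q)$ the function $\beta$ has bounded derivatives and $|\beta-1|\leq1/2$. For $\alpha$ as in the definition of $G$, set
$$
\widetilde\alpha:=\alpha\,e^{\rho_x/r}\,\beta^{-1}\big(\Theta(x,\cdot)/\Theta(x,q)\big)^{1/2}.
$$
Then $\|\widetilde\alpha\|_{C^{n+1}}\leq C$, by Lemma~\ref{l: derivatives}, and
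$$
\int_Xe^{i\sigma\rho_x}\alpha f\wrt\mu=\Theta(x,q)^{1/2}\,K_z(\widetilde\alpha f)(x).
$$
Expand $\widetilde\alpha$ in a Fourier series on the cube $[-1,1]^n$, in normal coordinates at $q$. The exponentials $e_\ell$, $\ell\in\BZ^n$, do not depend on $x$, $\sigma$ or $\alpha$, and the coefficients are bounded by $C(1+|\ell|)^{-n-1}$. Therefore
$$
\frac{G(x,q,\sigma)^2}{J(x,q)}\leq C\sum_{\ell\in\BZ^n}(1+|\ell|)^{-n-1}\,\big|K_z\big(e_\ell f\One_{B_1(q)}\big)(x)\big|^2,
$$
and (i) follows from Proposition~\ref{p: parametrix}.

Part (ii) for $p=2$ follows from (i) and Schwarz's inequality. For $p=1$ it follows from $F_j\leq C2^jf^\flat$ and \eqref{f: mass}. The remaining cases are obtained by interpolating the sublinear map $f\mapsto F_j(\cdot,q)$.
\end{proof}

\section{The maximal operator over shells}\label{s: shells}

For a nonnegative $\Gamma$-invariant function $F$ on $X\times X$, set
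$$
A_rF(x):=\int_{|d(x,q)-r|\leq1}F(x,q)\,\frac{\mathrm{d}\mu(q)}{J(x,q)}.
$$
For a function $f$ on $M$, set $\cA f:=\sup_{r\geq0}A_rF$, where $F(x,q)=|f(q)|$. The corresponding integrals over shells of any bounded width are at most $C\cA f$.

\begin{theorem}\label{t: shells}
The operator $\cA$ is bounded on $L^p(M)$ for every $p>1$.
\end{theorem}

\begin{proof}
\textit{Step I: a maximal operator on $T^1M$.} Let $R\geq2$ be a constant, to be fixed below. For a function $\Psi$ on $T^1M$, define
$$
\cH\Psi(u):=\sup_{t\geq0}\frac1{|O_t(u,R)|}\int_{O_t(u,R)}|\Psi(w)|\wrt w.
$$
The function $t\mapsto d(\gamma_w(t),\gamma_u(t))$ is nondecreasing. Hence, if $t\leq t'$ and $O_{t'}(u',R)$ meets $O_t(u,R)$, then $O_{t'}(u',R)\subseteq O_t(u,3R)$. Furthermore $|O_t(u,3R)|\leq C|O_t(u,R)|$, by Lemma~\ref{l: geometry}~(ii). Vitali's covering argument shows that $\cH$ is of weak type $(1,1)$ on each fibre $\Sigma_z$, uniformly in $z$. By interpolation and Fubini's theorem, $\cH$ is bounded on $L^p(T^1M)$.

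\smallskip
\textit{Step II: a geometric claim.} Suppose that $N$ is large, $2\leq r\leq N$ and $|d(x,y)-r|\leq1$. Denote by $m$ the point of $[x,y]$ at distance $r/2$ from $x$. For $v$ in $\Sigma_x$, write $z:=\gamma_v(N)$. We \textit{claim} that there is a constant $D$ such that the set $V_y$ of all $v$ for which both $[z,x]$ and $[z,y]$ pass within distance $D$ of $m$ has measure at least $c/J(x,m)$.

We use Gromov products $(\cdot|\cdot)_m$ based at $m$. Choose a constant $D_0$ for which the four point condition holds, and such that $(y_1|y_2)_m\leq D_0$ whenever $[m,y_1]$ and $[m,y_2]$ are orthogonal. Let $m'$ be a point at distance $3D_0+3$ from $m$, in a direction orthogonal to $[x,y]$. By Lemma~\ref{l: geometry}~(ii), the vectors $v$ for which $[x,z]$ passes within distance $2$ of $m'$ form a set of measure at least $c/J(x,m)$. For such $v$,
$$
d(z,m)\geq d(z,m')+d(m',x)-4-d(x,m)\geq d(z,m')+d(m,m')-2D_0-4,
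$$
so that $(z|m')_m>2D_0$. Since $(x|m')_m$ and $(y|m')_m$ are at most $D_0$, the four point condition forces $(x|z)_m$ and $(y|z)_m$ to be at most $2D_0$. The distance from $m$ to a segment exceeds the Gromov product of its endpoints by at most a constant, and the claim follows.

\smallskip
\textit{Step III: conclusion.} Set $\widetilde f(y):=\int_{B_R(y)}|f|\wrt\mu$ and $\Psi(w):=\widetilde f(\gamma_w(N))$. Fix $v$ in $\Sigma_x$, and let $u:=-g_Nv$, which belongs to $\Sigma_z$.

Suppose that $y$ is as in Step~II, that $v\in V_y$, and that $w_0\in\Sigma_z$ points towards $y$. Then $d(z,m)=N-r/2+O(1)$ and $d(z,y)=N+O(1)$. Thus $\gamma_u(N-r/2)$ and $\gamma_{w_0}(N-r/2)$ are within distance $C$ of $m$, and $\gamma_{w_0}(N)$ is within distance $C$ of $y$. If $R$ is large enough, then every $w$ in $O_N(w_0,2)$ belongs to $O_{N-r/2}(u,R)$ and satisfies $d(\gamma_w(N),y)<R$. Moreover, by Lemma~\ref{l: geometry},
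$$
\frac{|O_N(w_0,2)|}{|O_{N-r/2}(u,R)|}\asymp\frac{J(z,m)}{J(z,y)}\asymp\frac1{J(m,y)}.
$$
By Fubini's theorem,
$$
\cH\Psi(-g_Nv)\geq c\int_{|d(x,y)-r|\leq1}\One_{V_y}(v)\,\frac{|f(y)|}{J(m,y)}\wrt\mu(y).
$$
Integrate over $v$, and use the claim and Lemma~\ref{l: geometry}~(i). We obtain
$$
\sup_{2\leq r\leq N}\int_{|d(x,y)-r|\leq1}\frac{|f(y)|}{J(x,y)}\wrt\mu(y)\leq C\int_{\Sigma_x}\cH\Psi(-g_Nv)\wrt v.
$$
The map $v\mapsto-g_Nv$ preserves the measure of $T^1M$. Hence the $L^p(M)$ norm of the right hand side is at most $C\|\Psi\|_p=C\|\widetilde f\|_p$, which is at most $C\|f\|_p$ by H\"older's inequality and \eqref{f: transport}. Now let $N$ tend to infinity. The radii $r\leq2$ contribute at most $\widetilde f$, if $R>3$.
\end{proof}

The next lemma is the form in which we use this theorem. It reduces a supremum over all radii to finitely many of them.

\begin{lemma}\label{l: tail}
Suppose that $r_0$ and $s$ are integers, with $0\leq r_0\leq s$ and $s\geq4$, and that $h$ is a nonnegative function on $M$. Assume that
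\begin{equation}\label{f: stable}
F(x,q)\leq F(x',q)+h(q)
\end{equation}
whenever $d(x,q)\geq s$ and $x'$ is within distance $1$ of the point of $[q,x]$ at distance $s$ from $q$. Then, for $p>1$,
$$
\Big\|\sup_{r\geq r_0}A_rF\Big\|_p\leq C\sum_{k=r_0}^{s+1}\|A_kF\|_p+C\,\|h\|_p.
$$
\end{lemma}

\begin{proof}
If $r_0\leq r\leq s+1$, then $A_rF\leq\sum_{k=r_0}^{s+1}A_kF$. Suppose that $r>s+1$ and $|d(x,q)-r|\leq1$. The points $x'$ in the statement fill a ball of radius $1$, and they satisfy
$$
|d(x',q)-s|\leq1,\qquad|d(x,x')-(r-s)|\leq2,\qquad J(x,q)\asymp J(x,x')\,J(x',q).
$$
Average \eqref{f: stable} over $x'$, divide by $J(x,q)$, integrate in $q$, and exchange the order of integration. This gives $A_rF\leq C\cA(A_sF)+\cA h$, and Theorem~\ref{t: shells} applies.
\end{proof}

\section{Boundedness of $\cL$}\label{s: L}

\begin{theorem}\label{t: main}
Suppose that $M$ is in $\Xi_{a,b}$ and has dimension $n\geq2$. The following hold:
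\begin{enumerate}
\item[(i)] $\cL$ is bounded on $L^p(M)$ if and only if $p>p_n$;
\item[(ii)] if $\mu(M)<\infty$, $p>p_n$ and $f\in L^p(M)$, then
$$
\lim_{t\to\infty}L_tf(x)=\frac1{\mu(M)}\int_Mf\wrt\mu\qquad\hbox{for almost every $x$}.
$$
\end{enumerate}
\end{theorem}

\begin{proof}
The necessity in (i) is shown by Stein's example. Let $f(y)=d(o,y)^{1-n}/|\log d(o,y)|$ near a point $o$ of $M$, and $f=0$ elsewhere. Then $f$ is in $L^p(M)$ for $p\leq p_n$, but it is not integrable on any small sphere through $o$. Hence $\cL f=\infty$ near $o$.

For the sufficiency, by \eqref{f: local} we need only consider $t\geq7$.

\smallskip
\textit{Step I: decomposition.} Fix an even nonnegative function $\omega$ in $C_c^\infty(-1,1)$ with integral $1$. Set $\chi(q,y):=\omega(4d(q,y))/\int_X\omega(4d(q',y))\wrt\mu(q')$, where we assume that $\omega$ is constant near $0$. Then $\chi$ is $\Gamma$-invariant, has bounded derivatives, and has integral $1$ in $q$. For $r\geq5$ define
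$$
w_r(x,t):=\int_{\Sigma_x}f(\gamma_v(t))\int_X\omega(d(x,q)-r)\,\chi(q,\gamma_v(t))\wrt\mu(q)\wrt v
$$
if $t>0$, and $w_r(x,t):=0$ otherwise. This is continuous and compactly supported in $t$, and $L_tf(x)=\int_{t-2}^{t+2}w_r(x,t)\wrt r$ for $t\geq7$. Its Fourier transform in $t$ is
$$
W_r(x,\sigma):=\int_X\omega(d(x,q)-r)\,\Phi(x,q,\sigma)\wrt\mu(q),
$$
where
$$
\Phi(x,q,\sigma):=\int_Xe^{i\sigma d(x,y)}\,\frac{\chi(q,y)f(y)}{\Theta(x,y)}\wrt\mu(y).
$$
By Lemma~\ref{l: derivatives}, $|\Phi(x,q,\sigma)|\leq CG(x,q,\sigma)/J(x,q)$ when $d(x,q)\geq4$.

Let $\{\phi_j\}_{j\geq0}$ be a standard smooth dyadic partition of unity, with $\phi_j$ even and supported in $I_j$. Set $V_{j,r}f(x):=\sup_t|\phi_j(-i\partial_t)w_r(x,t)|$. Then
\begin{equation}\label{f: V}
V_{j,r}f\leq C\|f\|_\infty,\qquad V_{j,r}f\leq C\int_{I_j}|W_r(\cdot,\sigma)|\wrt\sigma\leq C\,A_rF_j,
\end{equation}
and
\begin{equation}\label{f: sum}
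\sup_{t\geq7}|L_tf|\leq\sum_{j=0}^\infty V_j^*f,\qquad\hbox{where}\quad V_j^*f:=\sup_{t\geq7}\int_{t-2}^{t+2}V_{j,r}f\wrt r.
\end{equation}

\smallskip
\textit{Step II: a single frequency.} Suppose that $1<p\leq2$. H\"older's inequality, \eqref{f: mass}, \eqref{f: transport} and Proposition~\ref{p: local}~(ii) give
\begin{equation}\label{f: single}
\|A_rF_j\|_p\leq Cr^C\,2^{j(1-n/p')}\,\|f\|_p\qquad\forall r\geq5.
\end{equation}
Set $s_j:=\lceil8j/a\rceil+5$, so that $e^{-as_j}\leq2^{-8j}$. Let $x$, $x'$ and $q$ be as in Lemma~\ref{l: tail}, with $s=s_j$. By Lemma~\ref{l: geometry}~(iii), $\rho_x-\rho_{x'}$ is constant on $B_1(q)$, up to an error $O(2^{-8j})$. Hence
$$
G(x,q,\sigma)\leq G(x',q,\sigma)+C|\sigma|\,2^{-8j}f^\flat(q),
$$
and $F_j$ satisfies \eqref{f: stable} with $h=C2^{-j}f^\flat$. By Lemma~\ref{l: tail} and \eqref{f: single},
\begin{equation}\label{f: all radii}
\Big\|\sup_{r\geq5}A_rF_j\Big\|_p\leq C(1+j)^C\big(2^{j(1-n/p')}+2^{-j}\big)\|f\|_p.
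\end{equation}

\smallskip
\textit{Step III: conclusion of the proof of {\rm (i)}.} If $n\geq3$ and $p_n<p\leq2$, then $p'<n$, and \eqref{f: all radii} is summable in $j$. By \eqref{f: V} and \eqref{f: sum}, $\cL$ is bounded on $L^p(M)$. Larger values of $p$ follow by interpolation with $L^\infty(M)$. If $n=2$, then we use \eqref{f: sum} and Proposition~\ref{p: surfaces} below.

\smallskip
\textit{Step IV: proof of {\rm (ii)}.} We may assume that $p<\infty$. By (i) and density, it suffices to consider $f$ in $C_c^\infty(M)$. The function $t\mapsto L_tf(x)$ is Lipschitz, uniformly in $x$. Hence, for $t\geq3$ and $0<\vep<1$,
$$
L_tf(x)=\frac1\vep\int_X\omega\Big(\frac{d(x,y)-t}\vep\Big)\frac{f(y)}{\Theta(x,y)}\wrt\mu(y)+O\big(\vep\,\|\nabla f\|_\infty\big).
$$
By Lemma~\ref{l: derivatives} and \eqref{f: mass}, the gradient of the first term is at most $C\vep^{-2}\|f\|_\infty$. Thus the bounded family $\{L_tf:t\geq3\}$ is equicontinuous.

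The geodesic flow of a manifold in $\Xi_{a,b}$ of finite volume is mixing for the measure $\mathrm{d}v\wrt\mu$ (see \cite[Theorems~7.2 and~8.1]{PPS}, and \cite{Eb} for topological mixing). Therefore $L_tf$ converges weakly to the mean of $f$. By equicontinuity it converges everywhere.
\end{proof}

\section{The case of surfaces}\label{s: surfaces}

In this section $n=2$, and we keep the notation of Section~\ref{s: L}. Now \eqref{f: all radii} with $p=2$ gives no decay in $j$. For small radii we gain decay from local smoothing, and for large radii from the orthogonality of different directions.

\begin{proposition}\label{p: surfaces}
For each $p$ in $(2,\infty)$ there is $\kappa>0$ such that $\|V_j^*f\|_p\leq C2^{-\kappa j}\|f\|_p$ for all $j\geq0$.
\end{proposition}

The proof requires three lemmata. The first is a quantitative form of the local smoothing theorem of \cite{So1,MSS} (see also \cite{BHS}). We use that theorem in the following special case. There exist $\kappa$ in $(0,1/2)$ and an integer $N$ such that, if $\alpha$ is supported in a fixed cube and $\|g\|_{C^N}\leq1/N$, then the operator
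\begin{equation}\label{f: model}
f\mapsto\int_\BR f\big(s,u_0+u_1s+u_2s^2+g(u,s)\big)\,\alpha(u,s)\wrt s
\end{equation}
maps $L^4(\BR^2)$ to $W^{1/4+\kappa,4}(\BR^3)$, with norm at most $C\|\alpha\|_{C^N}$.

\begin{lemma}\label{l: smoothing}
Suppose that $r\geq5$, and that $\alpha$ is a smooth $\Gamma$-invariant function on $X\times X$, supported where $|d(x,y)-r|\leq3$, whose derivatives of each order are at most $Ce^{Cr}$. Set $w(x,t):=\int_{\Sigma_x}\alpha(x,\gamma_v(t))f(\gamma_v(t))\wrt v$ for $t>0$. Then
$$
\Big(\int_M\|w(x,\cdot)\|_{C^\kappa}^4\wrt\mu(x)\Big)^{1/4}\leq Ce^{Cr}\,\|f\|_4.
$$
\end{lemma}

\begin{proof}
Call a function \textit{tame} if its derivatives of each order are at most $Ce^{Cr}$. By Gronwall's inequality the exponential maps are tame up to radius $r+4$, and their differentials do not contract. Hence $d$ and $\Theta^{\pm1}$ are tame, in both variables, near the support of $\alpha$.

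By \eqref{f: transport}, it suffices to bound the integral over a ball $B_1(o)$ of $X$ by $Ce^{Cr}\int_{B_{r+4}(o)}|f|^4\wrt\mu$. Since $W^{1/4+\kappa,4}(\BR)$ embeds in $C^\kappa(\BR)$, we may estimate the $W^{1/4+\kappa,4}$ norm of $w$ in $(x,t)$ instead. Let $\xi:=e^{-C_1r}$, with $C_1$ large. Using a tame partition of unity with at most $Ce^{Cr}$ elements, we may assume that $\alpha$ is supported within distance $\xi^2$ of a point $(x_0,y_0)$.

Take normal coordinates $(y_1,y_2)$ at $y_0$, with the second axis along $[x_0,y_0]$. Near $y_0$ the circle $S_t(x)$ is a graph $y_2=Y(x,t,y_1)$, with $Y$ tame. Let $u=(u_0,u_1,u_2)$ be the value of $(Y,Y',Y''/2)$ at $y_1=0$. We consider three variations of $(x,t)$ at $(x_0,d(x_0,y_0))$, and write $\Theta=\Theta(x_0,y_0)$.
\begin{enumerate}
\item[(a)] Increasing $t$ changes $u_0$ at unit rate.
\item[(b)] Moving $x$ at unit speed along the circle centred at $y_0$ fixes $u_0$, and changes $u_1$ at a rate comparable to $\Theta^{-1}$.
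\item[(c)] Moving $x$ radially away from $y_0$, with $t=d(x,y_0)$, fixes $u_0$ and $u_1$, and changes $u_2$ at a rate comparable to $\Theta^{-2}$.
\end{enumerate}
To check (c), let $j_0$ and $j_1$ be the solutions of the Jacobi equation from $y_0$ towards $x$ with initial data $(1,0)$ and $(0,1)$. The curvature of the circle at $y_0$ is $j_0(t)/j_1(t)$, whose derivative is $-j_1(t)^{-2}$.

Thus the Jacobian of $(x,t)\mapsto u$ is at least $ce^{-3br}$. On a neighbourhood of size $ce^{-Cr}$, with $C$ independent of $C_1$, this map is a diffeomorphism with tame inverse, and
$$
Y=u_0+u_1y_1+u_2y_1^2+y_1^3\,g_0(u,y_1).
$$
Here $u_2$ is bounded, and $g_0$ is tame with bounds independent of $C_1$. Extend $g_0$ by means of a cutoff with the same property. The substitution $(y_1,y_2)=(\xi s,\xi^2y_2')$, $(u_0,u_1)=(\xi^2u_0',\xi u_1')$ puts our operator in the form \eqref{f: model}, with $g=\xi s^3g_0(\xi^2u_0',\xi u_1',u_2,\xi s)$. If $C_1$ is large, then $\|g\|_{C^N}\leq1/N$ on the relevant cube. The new amplitude is tame, and the changes of variables alter the norms by factors at most $Ce^{Cr}$.
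\end{proof}

Set $\lambda:=2^j$, $\nu:=a/(2b)$ and $c_1:=\nu/16$. We orient $X$, so that angles have a sign. For $\lambda^{-1}\leq\delta\leq1$ let $k_\delta(\theta):=2\pi\delta^{-1}\omega(\theta/\delta)$, which has mean $1$ on the circle. For $s\geq5$ and $v$ in $\Sigma_x$ define
$$
U(v,\sigma):=\int_Xk_\delta\big(\angle(v,q)\big)\,\omega(d(x,q)-s)\,\Phi(x,q,\sigma)\wrt\mu(q),\qquad U^*(v):=\int_{I_j}|U(v,\sigma)|\wrt\sigma,
$$
where $\angle(v,q)$ is the angle from $v$ to $[x,q]$.

\begin{lemma}\label{l: sectors}
If $j\geq1$, then
$$
\|U^*\|_{L^2(T^1M)}^2\leq Cs^C\,\delta^{-1}\big(e^{-as}+\lambda^{-1/2-2c_1}\big)\,\|f\|_2^2.
$$
\end{lemma}

\begin{proof}
We begin with a geometric observation. Suppose that $y$ and $y'$ are at distance at least $s-2$ from $x$, that $\theta\geq e^{-as}$, and that the angle at $x$ between $y$ and $y'$ is at most $C\theta$. Then
\begin{equation}\label{f: Holder}
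|\nabla^k(\rho_y-\rho_{y'})(x)|\leq C\theta^\nu\qquad\forall k\geq1.
\end{equation}
This is trivial unless $\theta$ is small. In that case $[x,y]$ and $[x,y']$ stay within distance $1$ of each other up to time $T:=b^{-1}\log(1/\theta)-C\leq s-2$, by comparison with curvature $-b^2$. Apply Lemma~\ref{l: geometry}~(iii) to $y$ and to $y'$, comparing each with the point of $[x,y]$ at distance $T$ from $x$. The resulting bound $Ce^{-aT/2}$ is \eqref{f: Holder}.

Now fix $\sigma$ in $I_j$. We have
$$
\int_{\Sigma_x}|U(v,\sigma)|^2\wrt v=\iint\widetilde k(\theta)\,\omega(d(x,q)-s)\,\omega(d(x,q')-s)\,\Phi(x,q,\sigma)\,\overline{\Phi(x,q',\sigma)}\wrt\mu(q)\wrt\mu(q').
$$
Here $\theta=\theta(x)$ is the angle at $x$ from $q$ to $q'$. The function $\widetilde k:=k_\delta*k_\delta$ is even, is supported in $[-2\delta,2\delta]$, and satisfies $|\widetilde k^{(l)}|\leq C\delta^{-1-l}$. Set $\delta_1:=C_2e^{-as}+\lambda^{-1/2-2c_1}$, with $C_2$ large. Split $\widetilde k=k'+k''$ by a smooth even cutoff at scale $\delta_1$, so that $k'$ is supported where $|\theta|\leq2\delta_1$, and $k''$ where $|\theta|\geq\delta_1$.

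In the part with $k'$ we use the inequality $2|\Phi\Phi'|\leq C(G^2+G'^2)/(JJ')$, where primes indicate evaluation at $q'$. For fixed $q$, the integral of $1/J(x,q')$ over the relevant $q'$ is at most $C\delta_1$. Thus this part is at most
$$
C\,\frac{\delta_1}\delta\int_{|d(x,q)-s|\leq1}G(x,q,\sigma)^2\,\frac{\mathrm{d}\mu(q)}{J(x,q)}.
$$
By \eqref{f: transport} and Proposition~\ref{p: local}~(i), its integral over $M\times I_j$ is at most $Cs^C(\delta_1/\delta)\lambda^{-1}\|f\|_2^2$.

In the part with $k''$ we expand $\Phi$ and $\overline\Phi$ as integrals over $y$ and $y'$, and integrate over $x$ in $M$. By \eqref{f: transport}, we may instead let $y$ range over $M$ and $x$ over $X$. For fixed $q,q',y,y'$, the integral in $x$ is
$$
\int_Xe^{i\sigma\Psi}\,k''(\theta)\,\frac{\omega(d(x,q)-s)\,\omega(d(x,q')-s)}{\Theta(x,y)\,\Theta(x,y')}\wrt\mu(x),\qquad\Psi:=\rho_y-\rho_{y'}.
$$
The angle at $x$ between $y$ and $y'$ differs from $\theta$ by $O(e^{-as})$. Hence $|\nabla\Psi|\asymp|\theta|$ on the support of the integrand, if $C_2$ is large. There $|\theta|\leq2$ and $\sin\theta=\nabla\rho_q\wedge\nabla(\rho_{q'}-\rho_q)$. By \eqref{f: Holder}, all derivatives of positive order of $\Psi$ and of $\theta$ are $O(|\theta|^\nu)$. The chain rule gives
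$$
\big|\nabla^l\,[k''(\theta)]\big|\leq C\delta^{-1}|\theta|^{-l(1-\nu)},\qquad\Big|\nabla^l\frac{\nabla\Psi}{|\nabla\Psi|^2}\Big|\leq C|\theta|^{-1-l(1-\nu)}.
$$
Derivatives of the remaining factor are $O\big(1/(J(x,y)J(x,y'))\big)$, by Lemma~\ref{l: derivatives}. Therefore each integration by parts along $\nabla\Psi/|\nabla\Psi|^2$ gains a factor
$$
C\big(\lambda\,\delta_1^{2-\nu}\big)^{-1}\leq C\lambda^{-\nu/4}.
$$
After sufficiently many of them we take absolute values and use \eqref{f: transport} again. The part with $k''$ is then at most $C\lambda^{-3}\|\cA f\|_2^2\leq C\lambda^{-3}\|f\|_2^2$.

The lemma follows from these two estimates and Schwarz's inequality in $\sigma$.
\end{proof}

The last lemma says that, at frequency $\lambda$, a very large circle can be replaced by a superposition of arcs of circles of radius $s_j$.

\begin{lemma}\label{l: arcs}
Suppose that $j$ is large, and define $U$ with $s=s_j$ and $\delta=\lambda^{-1/2-c_1}$. If $R\geq3$, $r=s+R$ and $\sigma\in I_j$, then
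$$
\Big|W_r(x,\sigma)-e^{i\sigma R}\int_{\Sigma_x}U(g_Rv,\sigma)\wrt v\Big|\leq C\lambda^{-c_1}\int_{|d(x,q)-r|\leq2}G(x,q,\sigma)\,\frac{\mathrm{d}\mu(q)}{J(x,q)}.
$$
\end{lemma}

\begin{proof}
Write $x':=\gamma_v(R)$ and $\theta:=\angle(g_Rv,q)$. The second term on the left is obtained from $W_r(x,\sigma)$ on replacing the factor $\omega(d(x,q)-r)$ by
$$
\Omega_q(y):=\int_{\Sigma_x}k_\delta(\theta)\,\omega(d(x',q)-s)\,e^{i\sigma(R+d(x',y)-d(x,y))}\,\frac{\Theta(x,y)}{\Theta(x',y)}\wrt v
$$
inside the integral in $y$. If $|\theta|\leq\delta$, then comparison with curvature $-a^2$ gives
\begin{equation}\label{f: broken}
d(x,q)=R+d(x',q)+O(\delta^2)\qquad\hbox{and}\qquad d(x',m)\leq C\delta,
\end{equation}
where $m$ is the point of $[x,q]$ at distance $R$ from $x$. In particular, $\Omega_q$ vanishes unless $|d(x,q)-r|\leq2$. By the definition of $G$, it suffices to prove that, for such $q$,
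\begin{equation}\label{f: Omega}
\big\|\Omega_q-\omega(d(x,q)-r)\big\|_{C^3(B_1(q))}\leq C\lambda^{-c_1}.
\end{equation}
We examine the factors in $\Omega_q$ in turn. By \eqref{f: broken}, $\omega(d(x',q)-s)=\omega(d(x,q)-r)+O(\delta^2)$.

The phase $\sigma(R+\rho_{x'}-\rho_x)$ is $O(\lambda\delta^2)=O(\lambda^{-2c_1})$ at $q$. By Lemma~\ref{l: geometry}~(iii), its derivatives on $B_1(q)$ are $O(\lambda e^{-as/2})=O(\lambda^{-3})$. Thus the exponential is $1+O(\lambda^{-2c_1})$ in $C^3$.

If $y$ is in $B_1(q)$, then $|\angle(g_Rv,y)|\leq2\delta$. So $x'$ is within distance $C\delta$ of the point of $[x,y]$ at distance $R$ from $x$. By \eqref{f: Wronskian} and Lemma~\ref{l: derivatives},
$$
2\pi\,\frac{\Theta(x,y)}{\Theta(x',y)}=(1+O(\delta))\,\Theta(x,x')\,(\Delta\rho_x+\Delta\rho_y)(x').
$$
Lemma~\ref{l: geometry}~(iii) shows that $\Delta\rho_y(x')-\Delta\rho_q(x')=O(e^{-as/2})=O(\delta)$. Hence $\Theta(x,y)/\Theta(x',y)$ equals $(1+O(\delta))\,\Theta(x,q)/\Theta(m,q)$ on $B_1(q)$. Applying \eqref{f: LK} to the logarithms, we see that the same holds in $C^3$, with $O(\delta^{1/2})$ in place of $O(\delta)$.

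Finally, let $\ell$ be the arc length on $S_R(x)$, measured from $m$. Only the range $|\ell|\leq C\delta$ contributes. There $\mathrm{d}v=\mathrm{d}\ell/\Theta(x,x')$ and $|\mathrm{d}\theta/\mathrm{d}\ell|=(\Delta\rho_x+\Delta\rho_q)(m)+O(\delta)$, and $\theta=0$ at $\ell=0$. By \eqref{f: Wronskian},
$$
\int_{\Sigma_x}k_\delta(\theta)\wrt v=\frac{2\pi\,(1+O(\delta))}{\Theta(x,m)\,(\Delta\rho_x+\Delta\rho_q)(m)}=(1+O(\delta))\,\frac{\Theta(m,q)}{\Theta(x,q)}.
$$
Since $\delta^{1/2}\leq\lambda^{-c_1}$, these four estimates imply \eqref{f: Omega}.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{p: surfaces}]
By \eqref{f: V} and \eqref{f: all radii}, each $V_j^*$ is bounded on $L^2(M)$ and on $L^\infty(M)$, so we may assume that $j$ is large. Let $c_0$ be a small constant. We split the integral that defines $V_j^*$ according to three ranges of $r$. Each part is a sublinear operator, bounded on $L^\infty(M)$ uniformly in $j$.

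Suppose that $5\leq r\leq c_0j$. Lemma~\ref{l: smoothing} applies to $w_r$, and gives
$$
\|V_{j,r}f\|_4\leq Ce^{Cr}2^{-\kappa j}\|f\|_4\leq C2^{-\kappa j/2}\|f\|_4,
$$
if $c_0$ is small enough. Also $\|V_{j,r}f\|_2\leq Cj^C\|f\|_2$, by \eqref{f: single}. By interpolation, the norm of $V_{j,r}$ on $L^p(M)$ decays exponentially in $j$, and so does its integral over this range.

Suppose that $c_0j\leq r\leq s_j+3$. Define $U$ with $s=r$ and $\delta=1$. Then $W_r(x,\sigma)=\int_{\Sigma_x}U(v,\sigma)\wrt v$. By \eqref{f: V} and Lemma~\ref{l: sectors},
$$
\|V_{j,r}f\|_2^2\leq Cj^C\big(e^{-ac_0j}+2^{-j/2}\big)\|f\|_2^2.
$$
We integrate in $r$ and interpolate with $L^\infty(M)$.

It remains to consider $r\geq s_j+3$. Define $U$ as in Lemma~\ref{l: arcs}. By Lemma~\ref{l: sectors}, $\|U^*\|_2\leq Cj^C\lambda^{-c_1/2}\|f\|_2$. Let $F(x,q)$ be the value of $U^*$ at the unit vector at $q$ that points away from $x$. By Lemma~\ref{l: arcs} and integration in polar coordinates, this part of $V_j^*f$ is at most
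\begin{equation}\label{f: third}
C\sup_{R\geq3}A_RF+C\lambda^{-c_1}\sup_{r\geq5}A_rF_j.
\end{equation}
By \eqref{f: all radii}, the second term has $L^2$ norm at most $Cj^C\lambda^{-c_1}\|f\|_2$.

As for the first, Schwarz's inequality and \eqref{f: transport} give $\|A_RF\|_2\leq C\|U^*\|_2$ for every $R\geq3$. From the definition of $U$, the restriction of $U^*$ to $\Sigma_q$ is Lipschitz, with constant $C\lambda\delta^{-2}\cA f(q)$. Hence, by Lemma~\ref{l: geometry}~(iii), $F$ satisfies \eqref{f: stable} with $s=s_j$ and $h=C\lambda^{-1}\cA f$. Lemma~\ref{l: tail} and Theorem~\ref{t: shells} show that \eqref{f: third} has $L^2$ norm at most $Cj^C\lambda^{-c_1/2}\|f\|_2$. A last interpolation with $L^\infty(M)$ completes the proof.
\end{proof}

\section{Boundedness of $\cS$}\label{s: S}

In this section $M=X$. The domination argument of \cite{LMSV} appears here in its most direct form: the area measure is replaced by the model density, at a cost determined by \eqref{f: comparison}.

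\begin{theorem}\label{t: area}
Suppose that $X$ is a simply connected manifold in $\Xi_{a,b}$ and that $\tau<2$. Then $\cS$ is bounded on $L^p(X)$ for every $p>\max(\tau,p_n)$.
\end{theorem}

\begin{proof}
For $t\leq7$ the area average of $|f|$ is comparable to $L_t|f|$, and \eqref{f: local} applies. For integers $r\geq7$, denote by $\cS_r$ the part of $\cS$ with $r\leq t\leq r+1$, and set
$$
H_tf(x):=\int_{\Sigma_x}f(\gamma_v(t))\,\Theta(x,\gamma_v(t))^{1/2}\wrt v.
$$
Since $\mathrm{d}A=\Theta\wrt v$, \eqref{f: comparison} gives
\begin{equation}\label{f: domination}
\cS_rf\leq Ce^{(n-1)(b/2-a)r}\sup_{r\leq t\leq r+1}H_t|f|.
\end{equation}
Set $Qf(x):=\int_{|d(x,y)-r|\leq2}|f(y)|\,J(x,y)^{-1/2}\wrt\mu(y)$. The norm of $Q$ is at most $Cr$ on $L^2(X)$, by Lemma~\ref{l: KS}. It is at most $Ce^{(n-1)br/2}$ on $L^1(X)$ and on $L^\infty(X)$, by \eqref{f: comparison}.

Choose $\vp$ in $C_c^\infty(-1,1)$ with integral $1$ and vanishing moments of orders $1,\ldots,n$. Set $\psi:=2\vp(2\,\cdot)-\vp$ and $\widehat\psi(z):=\int\psi(u)e^{izu}\wrt u$. Then $\widehat\psi$ is entire, vanishes to order $n+1$ at $0$, and decays rapidly on horizontal strips. For $j\geq0$ and $0\leq k\leq n$, let $\psi_{j,k}$ be the function with Fourier transform $z^{-k}\widehat\psi(2^{-j}z)$. It is $(-i)^k$ times the $k$th primitive of $2^j\psi(2^j\cdot)$. It is supported in $[-2^{-j},2^{-j}]$ and bounded by $C2^{j(1-k)}$.

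For $r\leq t\leq r+1$ and $z=\sigma+i/r$, Fourier inversion gives
$$
P_jf(x,t):=\sum_{k=0}^n\int_X\psi_{j,k}(t-\rho_x)\,\beta_k\,\Theta^{-1/2}f\wrt\mu=\frac1{2\pi}\int_\BR\widehat\psi(2^{-j}z)\,e^{-izt}K_zf(x)\wrt\sigma.
$$
Set $P_j^*f:=\sup_{r\leq t\leq r+1}|P_jf(\cdot,t)|$. We have $\sum_{j<l}\psi_{j,0}=2^l\vp(2^l\cdot)-\vp$. The sums $\sum_{j<l}\psi_{j,k}$ with $k\geq1$ are uniformly bounded: for $k=1$ by the last formula, and for $k\geq2$ by a geometric series. Letting $l$ tend to infinity and using \eqref{f: beta}, we obtain
\begin{equation}\label{f: H}
\sup_{r\leq t\leq r+1}|H_tf|\leq\sum_{j=0}^\infty P_j^*f+Cr^n\,Qf.
\end{equation}
The first expression for $P_j$ shows that $P_j^*f\leq C2^jr^nQf$. In the second we use Schwarz's inequality, Proposition~\ref{p: parametrix}, and the estimate
$$
\int_\BR|\widehat\psi(2^{-j}z)|^2\,(1+|\sigma|)^{1-n}\wrt\sigma\leq C2^{j(2-n)}.
$$
Thus,
\begin{equation}\label{f: P}
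\|P_j^*f\|_1\leq Cr^C2^je^{(n-1)br/2}\|f\|_1,\qquad\|P_j^*f\|_2\leq Cr^C2^{j(1-n/2)}\|f\|_2.
\end{equation}

Suppose that $n\geq3$ and $\max(\tau,p_n)<p\leq2$. By interpolation, the norm of $P_j^*$ on $L^p(X)$ is at most $Cr^C2^{j(1-n/p')}e^{(n-1)br(1/p-1/2)}$, which is summable in $j$. The operator $Q$ obeys the same bound as $P_0^*$. By \eqref{f: domination} and \eqref{f: H},
$$
\|\cS_rf\|_p\leq Cr^C\,e^{(n-1)(b/p-a)r}\,\|f\|_p,
$$
and this is summable in $r$, because $p>\tau$.

Suppose that $n=2$. The term of $P_j^*$ with $k=0$ has norm at most $Ce^{Cr}2^{-\kappa j}$ on $L^4(X)$. This follows from Lemma~\ref{l: smoothing}, applied to $\Theta^{1/2}$ times a cutoff, because $\psi$ has integral $0$. The terms with $k\geq1$ have norm at most $Ce^{Cr}$ on $L^1(X)$ and $Ce^{Cr}2^{-j}$ on $L^\infty(X)$, so they satisfy the same bound on $L^4(X)$. Interpolate with the $L^2$ estimates for $P_j^*$ and $Q$. If $0<\vartheta<1$ and $1/p=(1-\vartheta)/2+\vartheta/4$, then we may again sum in $j$, and
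$$
\|\cS_rf\|_p\leq C_\vartheta\,r^C\,e^{(b/2-a+C\vartheta)r}\,\|f\|_p,
$$
where the constant in the exponent is independent of $\vartheta$. Since $b<2a$, this is summable in $r$ for all small $\vartheta$.

In both cases, the remaining values of $p$ follow by interpolation with $L^\infty(X)$.
\end{proof}

Stein's example shows that $\cS$ is never bounded on $L^p(X)$ for $p\leq p_n$. The other restrictions in Theorem~\ref{t: area} are already needed for balls. The following examples are $n$-dimensional versions of those in \cite[Remark~3]{Str}, \cite[Proposition~3.3]{LMSV} and \cite{MPSV}. We include the proof because we need them to belong to $\Xi_{a,b}$.

\begin{proposition}\label{p: examples}
Suppose that $n\geq2$. The following hold:
\begin{enumerate}
\item[(i)] if $1\leq p<\tau\leq2$, then there is a simply connected $X$ in $\Xi_{a,b}$ such that $\cS$ is unbounded on $L^p(X)$;
\item[(ii)] if $\tau>2$, then there is a simply connected $X$ in $\Xi_{a,b}$ such that $\cS$ is unbounded on $L^p(X)$ for every $p<\infty$.
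\end{enumerate}
\end{proposition}

\begin{proof}
Take $a_1$ in $(a,b)$ such that $pa_1<b$ in case (i), and $2a_1<b$ in case (ii). Let $\vp$ be a smooth function with $\vp(h)=a_1h$ for $h\leq0$, $\vp'(h)=b$ for large $h$, and $0\leq\vp''\leq a_1^2-a^2$. Endow $X=\BR^{n-1}\times\BR$ with the metric $e^{-2\vp(h)}|\mathrm{d}x|^2+\mathrm{d}h^2$. Its sectional curvatures lie between $-\vp'^2$ and $\vp''-\vp'^2$, so $X$ is in $\Xi_{a,b}$. Up to a bounded error, $\vp(h)=bh$ for $h\geq0$.

A path of length $R$ from height $h_0$ to height $h$ stays below the height $(R+h_0+h)/2$. Hence, for $R\geq1$, a ball of radius $R$ centred at height $h_0$ has measure at most
\begin{equation}\label{f: volume}
CR^n\max_{|h-h_0|\leq R}\exp\Big[(n-1)\Big(\vp\Big(\frac{R+h_0+h}2\Big)-\vp(h)\Big)\Big].
\end{equation}
For large $r$, set $E_l:=\{(x,h):|x|\leq e^{br},\ l\leq h\leq l+1\}$. Then $\mu(E_l)\asymp e^{(n-1)(br-\vp(l))}$, and $E_r$ has bounded diameter.

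First we prove (i). A ball of radius $r+C$ centred in $E_0$ contains $E_r$. Up to a bounded error, the difference in \eqref{f: volume} is piecewise linear in $h$, with values $a_1r$, $br/2$ and $0$ at $h=-r$, $0$ and $r$. Since $b<2a_1$, we get $\cM\One_{E_r}\geq cr^{-n}e^{-(n-1)a_1r}$ on $E_0$. Therefore
$$
\frac{\|\cM\One_{E_r}\|_p^p}{\|\One_{E_r}\|_p^p}\geq c\,r^{-np}\,e^{(n-1)(b-pa_1)r},
$$
which tends to infinity with $r$.

Next we prove (ii). Set $m:=(b/a_1-2)r$. A ball of radius $2r+m+C$ centred in $E_{-m}$ contains $E_0$. Now the difference in \eqref{f: volume} takes the values $br$, $2a_1r$, $br$ and $0$ at $h=-2r-2m$, $-2r$, $0$ and $2r$, and is linear in between, up to a bounded error. Thus $\cM\One_{E_0}\geq cr^{-n}$ on $E_{-m}$. Since $\mu(E_{-m})/\mu(E_0)\asymp e^{(n-1)a_1m}$ grows exponentially in $r$, the operator $\cM$ is unbounded on $L^p(X)$ for every finite $p$.

In both cases the conclusion follows, because $\cS$ dominates $\cM$.
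\end{proof}

\end{document}
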